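# Higher Néron functions: unipotent Kummer maps are rational and independent of ℓ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Betts proved that, for a $\mathbb G_m$-torsor on an abelian variety over a $p$-adic field, the unipotent Kummer maps at all primes $\ell$, including $\ell=p$, are given by one $\mathbb Q$-valued function, the Néron log-metric. We extend this to every smooth variety and every depth. The local Selmer schemes at all primes come from one affine space over $\mathbb Q$, and the Kummer maps come from one map to its rational points. This map is piecewise polynomial on skeleta and extends continuously to the Berkovich space.

## 1. Introduction

Let $K/\mathbb Q_p$ be finite, with residue field $k$ and valuation normalised by $v(p)=1$. Let $Y/K$ be a smooth geometrically connected variety, $b\in Y(K)$, and $n\ge1$. For a prime $\ell$, let $U^\ell$ be the maximal $n$-step quotient of the $\mathbb Q_\ell$-pro-unipotent étale fundamental group of $(Y_{\bar K},b)$. Let $P^\ell(x,y)$ be the corresponding torsor of paths from $x$ to $y$. Put
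$$\mathrm{Sel}_\ell=H^1(G_K,U^\ell(\mathbb Q_\ell))\quad(\ell\ne p),\qquad \mathrm{Sel}_p=H^1_{g/e}(G_K,U^p(\mathbb Q_p)).$$
As in [B17], $H^1_{g/e}$ is the set of de Rham torsors modulo equivariant isomorphism over $B_{\rm cris}^{\varphi=1}$. The Kummer map $j_\ell\colon Y(K)\to\mathrm{Sel}_\ell$ sends $y$ to $[P^\ell(b,y)]$.

### Previous results

- Let $Y=\mathcal L^\times$ be the $\mathbb G_m$-torsor of a line bundle on an abelian variety, and $n=2$. Betts [B17], extending [BDCKW], proved that for every $\ell$ one has $\mathrm{Sel}_\ell=\mathbb Q_\ell$ and $j_\ell$ is the Néron log-metric.
- For hyperbolic curves and $\ell\neq p$, Betts and Dogra [BD] embed $\mathrm{Sel}_\ell$ in $\mathcal V\otimes\mathbb Q_\ell$ for a rational vector space $\mathcal V$. They show that $j_\ell$ is an explicit $\mathcal V$-valued piecewise polynomial function on the reduction graph, independent of $\ell$.
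- For general $Y$, each $j_\ell$ is locally constant ([KT] for curves and $\ell\ne p$, [B22] in general). Betts and Litt [BL] proved weight–monodromy for $U^\ell$ and deduced that local Selmer schemes are affine spaces. These results treat one prime at a time.
- In the mixed Tate setting, a rational structure on the refined Selmer scheme is constructed in [CDL].

I know of no earlier comparison of the maps $j_\ell$ for different $\ell$ on a general variety.

### New results

**Theorem A.** There are a $\mathbb Q$-scheme $S$, with an action of a finite quotient of $G_K$, and a map $\lambda\colon Y(\bar K)\to S(\mathbb Q)$ with the following properties.

1. $S$ and $S^{G_K}$ are affine spaces, and $\lambda(Y(K))\subset S^{G_K}(\mathbb Q)$.
2. For every prime $\ell$, including $\ell=p$, there is a natural bijection $\iota_\ell\colon S^{G_K}(\mathbb Q_\ell)\to\mathrm{Sel}_\ell$ with $j_\ell=\iota_\ell\circ\lambda$.
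3. The bijection is algebraic. For $\ell\ne p$ it identifies $S^{G_K}_{\mathbb Q_\ell}$ with Kim's scheme $H^1(G_K,U^\ell)$. For $\ell=p$ it identifies $S^{G_K}_{\mathbb Q_p}$ with the moduli scheme of $D_{\rm pst}(U^p)$-torsors in $(\varphi,N,G_K)$-modules.
4. The pair $(S,\lambda)$ is functorial in $(Y,b)$ and unchanged by finite extension of $K$.

For $Y=\mathcal L^\times$ one has $S=\mathbb A^1$ and $\lambda$ is the Néron log-metric (§7). The coordinates of $\lambda$ can therefore be regarded as higher Néron functions.

To describe them, let $L/K$ be finite and let $(\mathcal X,\mathcal H)$ be a proper strictly semistable pair over $\mathcal O_L$, with horizontal divisor $\mathcal H$ and geometrically connected generic fibre. Put $Y'=\mathcal X_L\setminus\mathcal H$. Over $\mathcal O_L^{\rm nr}$, let $t_i$ be local equations for the components of the special fibre and of $\mathcal H$. A connected stratum $Z$ of the geometric special fibre, lying on exactly the components $i\in I(Z)$, has a face
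$$\Delta_Z=\Big\{r\in\mathbb R_{\ge0}^{I(Z)}:\sum_{i\text{ vertical}}r_i=v(\varpi_L)\Big\}.$$
The faces glue to the skeleton $\Sigma$. The map $\tau\colon (Y'_{\mathbb C_p})^{\rm an}\to\Sigma$, $y\mapsto(v(t_i(y)))_i$, is continuous [GRW, §4].

**Theorem B.** There are coordinates $S\cong S_1\times\dots\times S_n$, with each $S_m$ a $\mathbb Q$-vector space, such that the following hold.

1. For every such pair and every dominant $f\colon Y'\to Y_L$, there is a continuous $\Theta\colon\Sigma\to S(\mathbb R)$ with $\lambda\circ f=\Theta\circ\tau$ on $Y'(\bar K)$. On each face, the $S_m$-component of $\Theta$ is a polynomial of degree at most $m$ with rational coefficients.
2. The map $\lambda$ extends uniquely to a continuous map $Y_{\mathbb C_p}^{\rm an}\to S(\mathbb R)$.

**Corollary C.**

1. The relation $j_\ell(x)=j_\ell(y)$ is independent of $\ell$, including $\ell=p$.
2. The class of $P^p(b,y)$ lies in $H^1_f$ if and only if $P^\ell(b,y)$ has a $G_K$-invariant point for one, or equivalently every, $\ell\ne p$.
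3. The Zariski closure of $j_\ell(Y(K))$ is defined over $\mathbb Q$, is independent of $\ell$, and has dimension at most $\dim Y$.

The archimedean theorem of [B17] is not changed here.

The idea of the proof is that the Selmer scheme only sees the Frobenius eigenvalues of $\mathbb Q_\ell$ and $\mathbb Q_\ell(1)$. Rigid analytic motives give $\ell$-independent rational classes in these eigenspaces. For a general motive, asking that they span includes the Tate conjecture for divisors. For the fundamental group, Tate's theorem on abelian varieties is enough.

## 2. Quoted results

### 2.1 Weil–Deligne representations

For $\ell\ne p$, let $E=\mathbb Q_\ell$ and let $\mathcal D(K)$ be the category of Weil–Deligne representations over $E$. For $\ell=p$, let $E=\mathbb Q_p^{\rm nr}$ and let $\mathcal D(K)$ be the category of $(\varphi,N,G_K)$-modules. Each such module has an underlying $E$-linear Weil–Deligne representation.

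Fontaine's functor $D=D_{\rm pst}$ is an exact tensor functor from Galois representations (de Rham if $\ell=p$) to $\mathcal D(K)$; see [BL, §2]. We view $N$ as a map $V\to V(-1)$.

Call a vector *fixed* if it is invariant under $W_K$ (for $\ell\ne p$), or under $G_K$ and $\varphi$ (for $\ell=p$). It need not be killed by $N$. Fixed vectors form a $\mathbb Q_\ell$-structure on the Weil invariants, by Hilbert 90 when $\ell=p$. So taking fixed vectors is exact on Frobenius-semisimple objects.

Write $V^w$ for the part of $V$ on which the Frobenius eigenvalues have weight $w$. Write $T_jV\subset V(j)$ for the part on which they are roots of unity. Both functors are exact and are unchanged by finite extension of $K$.

Put $G=DU^\ell$ and $\mathfrak u=\operatorname{Lie}G$, with lower central series $C^\bullet$. By [BL, Theorems 1.3, 1.4 and §2], Frobenius is semisimple on $\mathcal O(G)$, and each $\mathrm{gr}_C^m\mathfrak u$ is an iterated extension of representations that are pure of negative weight. If $V$ is pure of weight $w<0$, then $N^{-w}\colon V^0\to V^{2w}$ is bijective. Hence:

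**(W)** Frobenius is semisimple on $\mathcal O(G)$, and $N$ is injective on $(\mathrm{gr}^m_C\mathfrak u)^0$ for all $m$.

### 2.2 Rigid analytic motives

All motives are compact and have rational coefficients. We write $h(X)$ for the cohomological motive of $X$, and $\tilde h(X)$ for its reduced part when $X$ is connected and pointed. Let $\mathcal T_L$ be the category of rigid analytic motives over $L$. Then $\mathcal T:=\mathcal T_{\mathbb C_p}=\varinjlim_L\mathcal T_L$, where $L$ runs over the finite extensions of $K$. We regard algebraic motives as rigid ones by analytification.

**(M1)** [BGV, Theorems 1.3 and 2.1] $\mathcal T$ is tensor equivalent to the category of pairs $M=(\Psi M,\ N\colon\Psi M\to\Psi M(-1))$, where $\Psi M$ is a motive over $\bar k$. There is a long exact sequence
$$\cdots\to\operatorname{Hom}_{\mathcal T}(M,M')\to\operatorname{Hom}(\Psi M,\Psi M')\to\operatorname{Hom}(\Psi M,\Psi M'(-1))\to\cdots.$$
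The functor $\xi A=(A,0)$ has right adjoint $\chi M=\operatorname{fib}(N)$. In particular, $\chi\xi A=A\oplus A(-1)[-1]$.

**(M2)** For an algebraic motive $M$ over $K$ and all sufficiently large finite $L/K$, we have $\chi M\cong(i^*j_*M_L)_{\bar k}$. Here $i$ and $j$ are the closed and generic points of $\operatorname{Spec}\mathcal O_L$.

The formula over $L$ is in [AGV, §3.8]. For large $L$ the motive $M_L$ is unipotent [BGV, Remark 1.9], and on unipotent motives $\chi$ commutes with extension of the base field.

**(M3)** For every $\ell$ there are cohomological functors $H^*\colon\mathcal T_L\to\mathcal D(L)$. They satisfy the Künneth formula and are compatible with extension of $L$ and with Galois conjugation. Naturally and compatibly with products:

- $H^*(M)=D\,H^*_{\text{ét}}(M)$ for algebraic $M$;
- $H^*(\xi A)$ is the $\ell$-adic cohomology of $A$ (rigid cohomology if $\ell=p$), with $N=0$.

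For $\ell\neq p$, see [BV] and [Ve, Proposition 5.1]. For $\ell=p$, the functor is Hyodo–Kato cohomology; see [BKV, §3] and [BGV, Theorem 1.7]. On algebraic varieties it agrees with Beilinson's version by the GAGA theorem of [Sh], hence with $D_{\rm pst}H^*_{\text{ét}}$ by [Bei, DN]. These comparisons respect the maps to de Rham cohomology, where compatibility with products can be checked.

### 2.3 The bar complex

For $x,y\in Y(\bar K)$, let $B_n(x,y)$ be the motive of the normalised bar complex of $Y$ with augmentations $x,y$, truncated at length $n$. It is an iterated extension of the motives $(\tilde h(Y)[1])^{\otimes m}$ for $0\le m\le n$. Shuffle and deconcatenation are morphisms of motives
$$B_a\otimes B_{n-a}\to B_n,\qquad B_n(x,z)\to B_n(y,z)\otimes B_n(x,y).$$

**(B)** (Chen, Beilinson; see [DG, §3] and [TD].) The dual of $H^0_{\text{ét}}(B_n(x,y))$ is $\mathbb Q_\ell[[\pi_1(Y_{\bar K};x,y)]]/I^{n+1}$, where $I$ is the augmentation ideal. The two morphisms above are dual to the coproduct $\Delta$ and to composition of paths.

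The étale statement follows from the Betti one by comparison. The isomorphism is Galois-equivariant for the following reason. As $y$ varies, the duals form a lisse sheaf on $Y$. The isomorphism sends a path to the parallel transport along it of the invariant vector given by $B_n(x,x)\to\mathbf 1$.

## 3. Rational structures in weights at most two

Let $\mathcal A$ be the thick subcategory of motives over $\bar k$ generated by $h(X)$ for $X$ smooth projective. Then $\mathcal A(-1)\subset\mathcal A$. Let $\mathcal T^{\rm eff}\subset\mathcal T$ be the thick subcategory generated by $\xi\mathcal A$, and call its objects *effective*.

Motivic cohomology vanishes in negative weight. So $\operatorname{Hom}(\mathbf 1,A(-1)[i])=0$ for $A\in\mathcal A$. Also, for any $A,A'$ and all $r\gg0$, we have $\operatorname{Hom}(A,A'(-r)[i])=0$ for all $i$.

Let $\mathcal K$ be the Kummer motive of $p$, with triangle
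$$\mathbf 1\to\mathcal K\to\mathbf 1(-1)\xrightarrow{[p]}\mathbf 1[1].$$
Its realisation has $N\neq0$. So there is a unique fixed vector $e\in H^0(\mathcal K)(1)$ with $Ne=1$. For $M\in\mathcal T$, put
$$F_0^i(M)=\operatorname{Hom}_{\mathcal T}(\mathbf 1,M[i]),\qquad F_1^i(M)=\operatorname{Hom}_{\mathcal T}(\mathcal K,M[i]),\qquad F_j=F_j^0.$$
Let $\nu\colon F_1\to F_0$ be restriction along $\mathbf 1\to\mathcal K$. These $\mathbb Q$-vector spaces and this map do not involve $\ell$.

Evaluation at $1$ and at $e$ gives morphisms of cohomological functors
$$c_j\colon F_j^i(M)\otimes_{\mathbb Q}E\to T_jH^i(M)\quad(j=0,1),\qquad N\circ c_1=c_0\circ\nu.\tag{1}$$

**Lemma 3.1.** For $A\in\mathcal A$, we have $F_j^i(\xi A)=\operatorname{Hom}(\mathbf 1(-j),A[i])$, and $c_j$ is the cycle class map up to a nonzero scalar.

*Proof.* By adjunction, naturally in $A$,
$$\operatorname{Hom}_{\mathcal T}(\mathbf 1(-j),\xi A[i])=\operatorname{Hom}(\mathbf 1(-j),A[i])\oplus\operatorname{Hom}(\mathbf 1(1-j),A[i-1]).$$
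For $j=0$ the second summand vanishes.

For $j=1$, the class $[p]$ lies in $(\bar k^\times\otimes\mathbb Q)\oplus\mathbb Q=0\oplus\mathbb Q$. It is nonzero because the realisation of $\mathcal K$ does not split. By naturality, composition with $[p]$ maps $F_0^{i-1}(\xi A)$ isomorphically onto the second summand. The long exact sequence for $\mathcal K$ then identifies the first summand with $F_1^i(\xi A)$, through $\mathcal K\to\mathbf 1(-1)$. This last map sends $e$ to a nonzero scalar. ∎

Call an effective $M$ *$m$-good* if, for every $\ell$, the map $c_1$ is bijective in degrees $i\le m$ and injective in degree $m+1$. By the five lemma, this property passes to extensions and summands. If $M$ is $m$-good, then $M[-1]$ is $(m+1)$-good. The $\infty$-good objects form a thick subcategory.

**Lemma 3.2.** Let $X,X'$ be smooth, projective and connected over $\bar k$.

1. For effective $M$, the map $c_0$ is bijective in all degrees. The Frobenius eigenvalues on $H^*(M)$ have weight $\ge0$. Those of weight $0$ are roots of unity. Those of weight $1$ occur, up to roots of unity, in $H^1$ of a curve over $\bar k$.
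2. $\xi h(X)$ is $1$-good.
3. All objects of $\mathcal T^{\rm eff}(-1)$ are $\infty$-good, and so is $\xi(\tilde h(X)\otimes\tilde h(X'))$.

*Proof.* Part 1 need only be checked for $\xi h(X)$. There it follows from Lemma 3.1, the Weil conjectures (Deligne, Katz–Messing), and the fact that $\operatorname{Alb}X$ is a quotient of a Jacobian.

For part 2, both sides of $c_1$ vanish outside degree $2$: the source because $\bar k^\times$ is torsion, and the target by weights. Since $\operatorname{Pic}^0(X)$ is torsion, the map in degree $2$ is $\operatorname{NS}(X)\otimes E\to T_1H^2(X)$. It is injective because $\operatorname{NS}(X)_{\mathbb Q}$ is detected by intersection with curves.

For $\xi h(X)(-1)$, Lemma 3.1 identifies $c_1$ with $c_0$ for $\xi h(X)$. This gives the first claim in part 3. For the second, the only nonzero degree is $2$. There $c_1$ is
$$\operatorname{Hom}\big(\operatorname{Alb}X,(\operatorname{Alb}X')^\vee\big)\otimes E\to T_1\big(H^1(X)\otimes H^1(X')\big).$$
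This is bijective by Tate's theorem, which includes semisimplicity of Frobenius ([Ta], and [WM] for $\ell=p$). ∎

For effective $M$, put $M_0=\bigoplus_iF_0^i(M)\otimes\mathbf 1[-i]$, and let $M_+$ be the cone of $M_0\to M$. In the stable $\infty$-category, $M\mapsto M_+$ is an exact functor, and it sends $\xi h(X)$ to $\xi\tilde h(X)$. So $M_+$ lies in the thick subcategory generated by the $\xi\tilde h(X)$. Lemma 3.2(3) gives
$$M_+\otimes M'_+\text{ is $\infty$-good for all effective }M,M'.\tag{2}$$

Call $M$ *good* if it is $0$-good and $H^i(M)=0$ for $i<0$. For good $M$, both maps (1) are isomorphisms in degree $0$. Extensions of good objects are good.

**Lemma 3.3.** If $M$ and $M'$ are good, so is $M\otimes M'$.

*Proof.* By Lemma 3.2(1), $M_0$ and $M'_0$ are sums of objects $\mathbf 1[-i]$ with $i\ge0$. Both sides of $c_1$ vanish on these in all degrees, so $M_+$ is $0$-good.

Now $M\otimes M'$ is an iterated extension of $M_0\otimes M'$, $M_+\otimes M'_0$ and $M_+\otimes M'_+$. The first two are sums of objects $M'[-i]$ and $M_+[-i]$ with $i\ge0$, so they are $0$-good. The third is covered by (2). Negative cohomology vanishes by the Künneth formula. ∎

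Let $M,M'$ be good, and put $V=H^0(M)$ and $V'=H^0(M')$. Then $H^0(M\otimes M')=V\otimes V'$. Lemma 3.2(1) gives $T_0(V\otimes V')=T_0V\otimes T_0V'$ and
$$T_1(V\otimes V')=(T_0V\otimes T_1V')\oplus(T_1V\otimes T_0V')\oplus T_1(V^1\otimes V'^1).\tag{3}$$

**Lemma 3.4.** We have $F_0(M\otimes M')=F_0M\otimes F_0M'$. There is also a decomposition
$$F_1(M\otimes M')=(F_0M\otimes F_1M')\oplus(F_1M\otimes F_0M')\oplus F_{\rm ab},$$
independent of $\ell$, which $c_1$ carries to (3) for every $\ell$.

*Proof.* The maps $c_j$ respect products with $F_0$, and they are isomorphisms by Lemma 3.3. So we only need an $\ell$-independent subspace $F_{\rm ab}$ whose image spans $T_1(V^1\otimes V'^1)$.

For a smooth projective curve $X/\bar k$, let $J$ be the summand of $\xi h(X)[1]$ with $H^0(J)=H^1(X)$. Then $J=J_+$ and $J^\vee=J(1)$, and both sides of $c_1$ vanish on $J$. With (2), this shows that $J\otimes M$ is $\infty$-good. Also $F_0^*(J\otimes M)=0$ by weights. Hence
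$$\operatorname{Hom}(J,M)=\operatorname{Hom}(\mathbf 1(-1),J\otimes M)=F_1(J\otimes M).$$
Realisation therefore gives an isomorphism
$$\operatorname{Hom}(J,M)\otimes E\cong T_0\operatorname{Hom}_E(H^0J,V).$$
By the last assertion of Lemma 3.2(1), it follows that $V^1$ is spanned by the images of morphisms $J\to M$, as $X$ varies.

Define $F_{\rm ab}$ as the sum of the images of $F_1(J\otimes J')$ under all $f\otimes f'$, with $f\colon J\to M$ and $f'\colon J'\to M'$. The functor $T_1$ is exact and $J\otimes J'$ is $\infty$-good. So $F_{\rm ab}$ spans exactly $T_1(V^1\otimes V'^1)$. ∎

**Proposition 3.5.** For every smooth variety $Y$ over a finite extension of $K$, the motive $h(Y)$ is effective and $1$-good.

*Proof.* **Step 1: if $\Psi M\in\mathcal A$, then $M$ is effective.** Put $M^{(0)}=M$, and let $M^{(r+1)}$ be the cone of $\xi\chi M^{(r)}\to M^{(r)}$. By (M1), $\Psi M^{(r)}\cong\Psi M(-r)$, so $\chi M^{(r)}\in\mathcal A$. The map $M\to M^{(r)}$ therefore has effective fibre. For $r\gg0$ this map is zero, by the exact sequence in (M1). So $M$ is a summand of its fibre.

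**Step 2: $Y$ projective.** We may assume $Y$ is geometrically connected. Put $M=h(Y)$. By de Jong [dJ, Theorem 6.5], for some $L$ as large as we like, $Y_L$ has an alteration with a projective strictly semistable model $\mathcal X/\mathcal O_L$. Then $M_L$ is a summand of $h(\mathcal X_L)$. By (M2), $\chi M$ is a summand of $A=(i^*j_*h(\mathcal X_L))_{\bar k}$.

Proper base change and localisation give a triangle $A'\to h(\mathcal X_{\bar k})\to A$, where $A'$ is cohomology with support in the special fibre. By absolute purity [CD], $A'$ is an iterated extension of objects $h(Z)(-c)[-2c]$. Here $Z$ runs over the strata and $c\ge1$ is the codimension in $\mathcal X$. Each $Z$ is the complement of a strict normal crossings divisor in a smooth projective variety, so $h(Z)\in\mathcal A$. Thus $A'\in\mathcal A(-1)$.

By Mayer–Vietoris, $h(\mathcal X_{\bar k})$ is an iterated extension of objects $h(X)[-r]$, with $X$ smooth projective and $r\ge0$. Lemma 3.2 now shows that $A\in\mathcal A$ and that $\xi A$ is $1$-good. The same holds for the summand $\chi M$.

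The map $N^r\colon\Psi M\to\Psi M(-r)$ has fibre in $\mathcal A$ and vanishes for $r\gg0$. Hence $\Psi M\in\mathcal A$. Step 1, applied to $M$ and to $M^{(1)}(1)$, shows that $M$ is effective and $M^{(1)}\in\mathcal T^{\rm eff}(-1)$. The triangle $\xi\chi M\to M\to M^{(1)}$ shows that $M$ is $1$-good.

**Step 3: general $Y$.** Choose a dense open $Y^\circ\subset Y$ that is also dense open in a smooth projective $X$. Stratify the two complements by smooth varieties $Z$. By purity, the fibres of $h(Y)\to h(Y^\circ)$ and $h(X)\to h(Y^\circ)$ are iterated extensions of objects $h(Z)(-c)[-2c]$ with $c\geq 1$. By induction on dimension they lie in $\mathcal T^{\rm eff}(-1)$, so they are $\infty$-good. The result passes from $X$ to $Y^\circ$, and then to $Y$. ∎

For geometrically connected $Y$, it follows that $\tilde h(Y)[1]$ is good. By Lemma 3.3, **all $B_m(x,y)$ and all their tensor products are good**.

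## 4. Construction of $S$ and $\lambda$

Put $R(x,y)=H^0(B_n(x,y))^\vee$ and $\mathsf R_j(x,y)=F_j(B_n(x,y))^\vee$. For every $\ell$,
$$\mathsf R_0\otimes E=T_0R=R^0,\qquad\mathsf R_1\otimes E=T_{-1}R.$$
By (1), the rational map $\partial=-\nu^\vee\colon\mathsf R_0\to\mathsf R_1$ realises $N$. By (B) and Lemma 3.4, there are rational maps
$$\mathsf R_i(y,z)\otimes\mathsf R_j(x,y)\to\mathsf R_{i+j}(x,z)\qquad(i+j\le1)$$
that realise composition for every $\ell$. Identities among these maps can be checked after tensoring with $E$.

The scheme $DP^\ell(x,y)$ is the locus of group-like elements of $R(x,y)$. These are the $\gamma$ with counit $1$ and $\Delta\gamma=\gamma\otimes\gamma$ on each $B_a\otimes B_{n-a}$. Similarly, $\mathfrak u$ is the space of primitive elements of $R(b,b)$; see [B17, §2.1].

These equations are given by morphisms of good motives, so they make sense over $\mathbb Q$. Define

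- $\Gamma(x,y)\subset\mathsf R_0(x,y)$, the $\mathbb Q$-scheme of group-like elements, and $\Gamma=\Gamma(b,b)$;
- $\mathfrak g\subset\mathsf R_0(b,b)$ and $\mathfrak a\subset\mathsf R_1(b,b)$, the spaces of primitive elements.

Then
$$\Gamma(x,y)_E=DP^\ell(x,y)\cap R(x,y)^0,\qquad\mathfrak g\otimes E=\mathfrak u^0,\qquad\mathfrak a\otimes E=T_{-1}\mathfrak u.\tag{4}$$

All weights of $R$ are $\le0$, so the weight-zero component of a group-like element is group-like. Hence each $\Gamma(x,y)$ is nonempty. These schemes form a groupoid, and $\Gamma=\exp\mathfrak g$ is unipotent. In particular, the $\Gamma$-torsor $\Gamma(b,y)$ has a rational point.

The operator $N$ is a derivation for composition and a coderivation for $\Delta$. So $\gamma^{-1}\partial\gamma\in\mathfrak a$ for $\gamma\in\Gamma(b,y)$. Replacing $\gamma$ by $\gamma g$ changes this element by the right action
$$a\cdot g=g^{-1}ag+g^{-1}\partial g\qquad(a\in\mathfrak a,\ g\in\Gamma).$$
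We define
$$S=\mathfrak a/\Gamma,\qquad\lambda(y)=[\gamma^{-1}\partial\gamma]\quad\text{for any }\gamma\in\Gamma(b,y)(\mathbb Q).$$

Since $\mathcal K$ and $B_n(b,b)$ are defined over $K$, the group $G_K$ acts on all these data. It acts through a finite quotient, because the spaces are finite-dimensional and each morphism is defined over a finite extension.

**Lemma 4.1.** There is a $G_K$-stable subspace $S_1\oplus\dots\oplus S_n\subset\mathfrak a$ for which the action map $(\bigoplus S_m)\times\Gamma\to\mathfrak a$ is an isomorphism of schemes. The resulting projection $\mathfrak a\to S_m$ is polynomial of degree at most $m$.

*Proof.* The subspace $C^m\mathfrak u$ is the kernel of restriction to $B_{m-1}$. It therefore induces rational filtrations on $\mathfrak g$ and $\mathfrak a$, with $[C^i\mathfrak g,C^j\mathfrak a]\subset C^{i+j}\mathfrak a$. By (W), $\partial\colon\mathrm{gr}^m\mathfrak g\to\mathrm{gr}^m\mathfrak a$ is injective.

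Choose a $G_K$-stable splitting $\mathfrak g=\bigoplus\mathfrak g_m$ of the filtration. Choose $G_K$-stable subspaces $S_m$ with
$$C^m\mathfrak a=S_m\oplus\partial\mathfrak g_m\oplus C^{m+1}\mathfrak a.$$
For $s=\sum s_m$ and $g=\sum g_m$, we have
$$s\cdot\exp g=e^{-\operatorname{ad}g}s+\frac{1-e^{-\operatorname{ad}g}}{\operatorname{ad}g}\,\partial g.$$
Its component in $S_m\oplus\partial\mathfrak g_m$ is $s_m+\partial g_m$ plus a polynomial in the $s_i,g_i$ with $i<m$. In each monomial of that polynomial, the indices sum to at most $m$. We can therefore solve uniquely for $(s_m,g_m)$ by induction on $m$, and the solution has degree at most $m$. ∎

Thus $S\cong\bigoplus S_m$ is an affine space. Taking $G_K$-invariants in the lemma shows that $S^{G_K}$ is also an affine space, and that for every $\mathbb Q$-algebra $\Lambda$
$$S^{G_K}(\Lambda)=(\mathfrak a^{G_K}\otimes\Lambda)\big/\Gamma^{G_K}(\Lambda).\tag{5}$$

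If $y\in Y(K)$, then $\Gamma(b,y)(\mathbb Q)$ has a $G_K$-invariant point, because a finite group has trivial $H^1$ with values in a unipotent group over $\mathbb Q$. So $\lambda(y)\in S^{G_K}(\mathbb Q)$.

The construction is functorial in $(Y,b)$. It takes place in $\mathcal T$, so it is unchanged by finite extension of $K$. This proves parts 1 and 4 of Theorem A.

## 5. Comparison with Galois cohomology

For a single prime, descriptions of local Selmer sets by Frobenius-invariant paths go back to [BD, BL]. We need the following version. For a $\mathbb Q_\ell$-algebra $\Lambda$, let $\mathcal M(\Lambda)$ be the set of isomorphism classes of right $G$-torsors over $\Lambda$ in $\operatorname{Ind}\mathcal D(K)$.

**Lemma 5.1.** Every such torsor $P$ has a fixed point.

*Proof.* Let $\Phi_u$ be the unipotent part of Frobenius on $\mathcal O(P)$. It commutes with $N$ and with the Weil group. It is trivial on $\mathcal O(G)$ by (W), so it is an automorphism of the torsor $P$.

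Suppose it is trivial on $P/C^mG$. Then it acts on $P/C^{m+1}G$ by translation by an element of $\mathrm{gr}_C^m\mathfrak u\otimes\Lambda$. This element is Weil-invariant and killed by $N$, so it is zero by (W). By induction, $\Phi_u=1$.

The fibre of $P/C^{m+1}G\to P/C^mG$ over a fixed point is a torsor under a vector group. After forgetting $N$, it corresponds to a Frobenius-semisimple extension of $\mathbf 1\otimes\Lambda$ by $\mathrm{gr}_C^m\mathfrak u\otimes\Lambda$. Taking fixed vectors is exact, so the fibre has a fixed point. Induct on $m$. ∎

**Lemma 5.2.** $\mathcal M(\Lambda)=S^{G_K}(\Lambda)$, naturally in $\Lambda$. Under this identification, $DP^\ell(b,y)$ corresponds to $\lambda(y)$.

*Proof.* The maps $c_j$ are Galois-equivariant, and for $\ell=p$ they send rational classes to $\varphi$-invariant vectors. By (4), the fixed points of $G$ over $\Lambda$ are therefore $\Gamma^{G_K}(\Lambda)$. Likewise the fixed vectors of $\mathfrak u(-1)\otimes\Lambda$ are $\mathfrak a^{G_K}\otimes\Lambda$.

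A fixed point $\gamma$ of $P$ identifies $P$ with $G$, compatibly with all structure except $N$. The monodromy becomes $u\mapsto au+Nu$, where $a=\gamma^{-1}N\gamma$ is fixed. Conversely, every fixed $a$ defines a torsor $G_a$ in this way. Replacing $\gamma$ by $\gamma g$ replaces $a$ by $a\cdot g$. Now apply Lemma 5.1 and (5).

For a path torsor, take $\gamma\in\Gamma(b,y)(\mathbb Q)^{G_K}$. Then $a=\gamma^{-1}\partial\gamma$. ∎

It remains to identify $\mathcal M$ with Galois cohomology. Recall that the conilpotency filtration on $\mathcal O(P)$ has the same graded pieces as that on $\mathcal O(G)\otimes\Lambda$ [B17, §2.2].

**The case $\ell\ne p$.** The functor $D$ is fully faithful. Its essential image consists of the objects whose Frobenius eigenvalues are $\ell$-adic units, so it is closed under extensions. Hence $D$ identifies Galois-equivariant $U^\ell$-torsors over $\Lambda$ with $G$-torsors over $\Lambda$. The former are classified by $H^1(G_K,U^\ell(\Lambda))$ [Kim, Proposition 1].

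**The case $\ell=p$.** We follow the argument given for semistable groups in [B17, §4.4]. The functor $D$ defines a map $H^1_g(G_K,U^p(\mathbb Q_p))\to\mathcal M(\mathbb Q_p)$.

To see that it is surjective, give $\mathcal O(G_a)$ the Hodge filtration of $\mathcal O(G)$. Its conilpotency graded pieces are weakly admissible, so it is ind-weakly admissible. By Colmez–Fontaine [CF], $G_a$ comes from a de Rham torsor.

To find the fibres, note that for de Rham $V$ there is a natural identification, compatible with tensor products,
$$\operatorname{Hom}_{G_K}(V,B_{\rm cris}^{\varphi=1})=\operatorname{Hom}_{\mathcal D(K)}(DV,\mathbf 1).$$
Apply it to algebra maps out of $\mathcal O(\operatorname{Isom}(P,P'))$. It shows that $P$ and $P'$ are equivariantly isomorphic over $B_{\rm cris}^{\varphi=1}$ if and only if $DP\cong DP'$. Thus $\mathrm{Sel}_p=\mathcal M(\mathbb Q_p)$.

This completes the proof of Theorem A. ∎

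## 6. Proof of Theorem B

Use the coordinates of Lemma 4.1. We may assume $L=K$, and we may compute $\lambda$ at a single prime $\ell\ne p$.

Trivialise $\mathbb Z_\ell(1)$, and let $\kappa\colon I_K\to\mathbb Z_\ell$ be the Kummer character of $p$. Identify $DV$ with $V$ in the usual way, so that an open subgroup of inertia acts by $\exp(\kappa N)$.

**Step 1: $\lambda$ is a function of inertia alone.** The scheme $\mathcal X$ and the components of $\mathcal H$ are proper and semistable, so inertia acts unipotently on the cohomology of their generic fibres. By the Gysin sequence it acts unipotently on $H^1(Y'_{\bar K})$. Since $f$ is dominant, the same holds for $H^1(Y_{\bar K})$, and hence for $\mathfrak u$.

Form the unipotent group $\tilde U=U^\ell\rtimes\mathbb G_a$, where the generator $\mathsf n$ of $\operatorname{Lie}\mathbb G_a$ acts by $N$. We obtain a continuous homomorphism with pro-$\ell$ image
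$$\rho\colon\pi_1(Y_{K^{\rm nr}},b)=\pi_1(Y_{\bar K},b)\rtimes I_K\to\tilde U(\mathbb Q_\ell).$$

A point $y\in Y(\bar K)$ and an étale path $\gamma$ from $b$ to $y$ give a section over a small open subgroup of $I_K$. Along this section,
$$\rho=\exp(\kappa N_y),\qquad N_y=\mathsf n+\gamma^{-1}N\gamma.$$
The $\tilde U$-conjugates of $\mathsf n+a$ are the elements $\mathsf n+a\cdot u$ with $u\in U^\ell$, where $a\cdot u=u^{-1}au+u^{-1}Nu$. This holds because $\tilde U=\exp(\mathbb Q_\ell(\mathsf n+a))\,U^\ell$.

Let $\mathfrak m=\bigoplus_{w\le-2}\mathfrak u^w$. Let $\mathrm{pr}\colon\mathfrak m\to T_{-1}\mathfrak u=\mathfrak a\otimes\mathbb Q_\ell$ be the Frobenius-equivariant projection. The action $a\mapsto a\cdot u$ preserves $\mathfrak m$. The weight-zero part $u_0\in\Gamma(\mathbb Q_\ell)$ of $u$ is invariant under a power of Frobenius, so conjugation by it commutes with $\mathrm{pr}$. Taking weight $-2$ parts gives
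$$\mathrm{pr}(a\cdot u)=\mathrm{pr}(a)\cdot u_0.$$

Therefore
$$\theta\colon\mathsf n+\mathfrak m\to S(\mathbb Q_\ell),\qquad\mathsf n+a\mapsto[\mathrm{pr}(a)]$$
is invariant under conjugation. By Lemma 4.1, its $S_m$-component is polynomial of degree at most $m$.

For $\gamma_0\in\Gamma(b,y)(\mathbb Q)$, the element $N_y$ is conjugate to $\mathsf n+\gamma_0^{-1}\partial\gamma_0$. Hence
$$N_y\in\mathsf n+\mathfrak m,\qquad\theta(N_y)=\lambda(y).\tag{6}$$

**Step 2: local monodromy.** Let $\bar x$ be a geometric point of a stratum $Z$. Remove the divisor $\prod t_i=0$ from the strict henselisation of $\mathcal X$ at $\bar x$. By Abhyankar's lemma, the maximal pro-$\ell$ quotient of the fundamental group of the result is $\mathbb Z_\ell^{I(Z)}$, through the Kummer characters $\kappa_i$ of the $t_i$. So $\rho$ pulls back along $f$ to $\exp(\sum\kappa_iN_i)$, for a commuting tuple $(N_i)_{i\in I(Z)}$ in $\operatorname{Lie}\tilde U$. The tuple is well defined up to simultaneous conjugacy.

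Under generisation to a point of a stratum $Z'$, the $t_i$ with $i\notin I(Z')$ become units. The tuple is then replaced by its subtuple indexed by $I(Z')$. Generising to the generic point of $Z$ shows that the conjugacy class of the tuple depends only on $Z$.

If $y\in Y'(\bar K)$ reduces to $\bar x$, then $\kappa_i$ pulls back along $y$ to $v(t_i(y))\,\kappa$. By (6),
$$\lambda(f(y))=\theta\Big(\sum_{i\in I(Z)}v(t_i(y))\,N_i\Big).$$

By Hensel's lemma, every rational interior point of $\Delta_Z$ equals $\tau(y)$ for some such $y$. These points are Zariski dense in the affine span of $\Delta_Z$. So $r\mapsto\sum r_iN_i$ maps that span into $\mathsf n+\mathfrak m$, and
$$\Theta_Z(r)=\theta\Big(\sum r_iN_i\Big)$$
is a polynomial map with the stated degree bounds.

The map $\Theta_Z$ takes rational values on a Zariski dense set of rational points, so it has rational coefficients. The subtuple property shows that the $\Theta_Z$ agree on common faces. They glue to the required $\Theta$, which proves part 1.

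**Step 3: descent.** Apply [dJ, Theorem 6.5] to a compactification of $Y$ over $\mathcal O_K$ and its boundary. This gives a pair as above with $f$ proper and surjective.

The two pullbacks of $\Theta\circ\tau$ to the analytification of $Y'\times_{Y_L}Y'$ are continuous. They agree on $\bar K$-points, which are dense, so they are equal. This analytification surjects onto the topological fibre product, so $\Theta\circ\tau$ is constant on the fibres of $f^{\rm an}$.

The proper surjection $f^{\rm an}$ is a quotient map. Hence $\Theta\circ\tau$ descends to a continuous map on $Y_{\mathbb C_p}^{\rm an}$. It is unique by density of $Y(\bar K)$. ∎

## 7. Consequences

*Proof of Corollary C.* For every $\ell$, Theorem A shows that $j_\ell(x)=j_\ell(y)$ if and only if $\lambda(x)=\lambda(y)$. This is part 1.

Take $x=b$. For $\ell\ne p$, the condition says that $P^\ell(b,y)$ has an invariant point. For $\ell=p$, it says that the class lies in $H^1_e$. By (W), $D_{\rm cris}^{\varphi=1}(U^p)=1$, so $H^1_e=H^1_f$ by [B17, §6.3]. This gives part 2.

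The Zariski closure of a set of rational points commutes with field extension. By Theorem B, applied to a de Jong alteration, $\lambda(Y(K))$ lies in finitely many polynomial images of faces, each of dimension at most $\dim Y$. This gives part 3. ∎

**Curves.** Let $Y$ be a hyperbolic curve and $n\ge3$. Combining Corollary C(2) with the relative Oda–Tamagawa criterion of [BD] gives its $p$-adic version. The class of $P^p(b,y)$ lies in $H^1_f$ if and only if $b$ and $y$ have the same image in the stable reduction graph.

**Line bundles on abelian varieties.** For $\mathbb G_m$ we have $\Gamma=1$ and $\mathfrak a=\mathbb Q$. With the normalisation $\lambda(p)=1$, Kummer theory gives $\lambda=v$.

Now let $Y=\mathcal L^\times$ over an abelian variety $A$, with $b$ above the origin and $n=2$. The central extension of $V_\ell A$ by $\mathbb Q_\ell(1)$ gives $\mathfrak g=\mathfrak g_A$ and an exact sequence
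$$0\to\mathbb Q\to\mathfrak a\to\mathfrak a_A\to0.$$
Since $V_\ell A$ is pure of weight $-1$, the map $\partial\colon\mathfrak g_A\to\mathfrak a_A$ is bijective. So $\Gamma$ acts simply transitively on $\mathfrak a_A$, and the inclusion of the fibre $\mathbb G_m$ induces $\mathbb A^1\cong S$.

Betts's characterisation of the Néron log-metric [B17, §3], applied at any one $\ell\ne p$, identifies it with $\lambda$. Theorem A for this $Y$ is thus the conjunction of the $\ell$-adic and $p$-adic main theorems of [B17].
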